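# Behavior near the extinction time in stochastic heat equations: a universal profile without the branching property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study nonnegative solutions of $\partial_tu=\frac12\partial_x^2u+b(u)+\sigma(u)\dot W$ on the line, where $\sigma$ is regularly varying at $0$ with index $\gamma\in(0,1)$ and $b$ is of higher order. We prove that a solution which dies does so at a single point. Seen backwards from that point and rescaled, it converges to a self-similar process whose law depends only on $\gamma$. For $b=0$ and $\sigma(u)=u^\gamma$ the convergence holds in total variation, at a polynomial rate, and the occupation measure of the limit is the unique invariant measure in a natural class. Results of this type were obtained by Tribe for superprocesses and by Goldschmidt and Haas for self-similar fragmentations, using the branching property. That property fails here. We replace it by a coupling in which two dependent solutions add up to a third.

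## 1. Introduction and main results

Consider a population on the real line whose density $u_t(x)$ diffuses and fluctuates according to

$$\partial_tu=\tfrac12\partial_x^2u+b(u)+\sigma(u)\dot W,\tag{1.1}$$

where $\dot W$ is space-time white noise. The state space is

$$\mathcal E=\Big\{f\in C(\mathbb R,[0,\infty)):\ \sup_xe^{n|x|}f(x)<\infty\text{ for all }n\Big\},$$

with the topology of these weighted norms. A *solution* is a continuous adapted $\mathcal E$-valued process, on some filtered space carrying a white noise, which satisfies (1.1) in the sense of distributions. Its initial value may be random and is, by default, nonzero. We assume throughout:

**(H)** The functions $b$ and $\sigma$ are continuous on $[0,\infty)$. The function $\sigma$ is positive on some interval $(0,h_0]$ and regularly varying at $0$ with index $\gamma\in(0,1)$. For some $\gamma'>\gamma$, we have $b(v)=O(v^{\gamma'})$ as $v\to0$.

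The basic example is the equation of Mueller and Perkins [15],

$$\partial_tu=\tfrac12\partial_x^2u+u^\gamma\dot W.\tag{1.2}$$

For $\gamma=1/2$ it describes super-Brownian motion. Hypothesis (H) also covers the scaling limits of the long-range contact and voter processes [16], the second of which is the stochastic FKPP equation.

Since $\gamma<1$, the noise dominates at low densities and can destroy the population. The *extinction time* is

$$\zeta=\inf\{t\ge0:u_t=0\}.$$

Our aim is to describe the solution just before $\zeta$. Set

$$a=\frac1{2-2\gamma},\qquad \nu=\frac{a+1}2,\qquad \ell(h)=\Big(\frac h{\sigma(h)}\Big)^2.$$

The number $\ell(h)$ is the width at which diffusion and noise balance for a population of height $h$. We put $u_t=u_0$ for $t<0$. The main result is the following.

**Theorem 1.1.** *For each $\gamma\in(0,1)$ there is a process $U=(U_t,t\ge0)$ such that the following holds for every solution of* (1.1) *under* (H).

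(i) *Almost surely on $\{\zeta<\infty\}$, there is a point $X$ such that $\operatorname{supp}u_t\to\{X\}$ in the Hausdorff distance as $t\uparrow\zeta$.*

(ii) *Conditionally on any event $B\subset\{\zeta<\infty\}$ of positive probability,*

$$\Big(h^{-1}u_{\zeta-\ell(h)^2t}\big(X+\ell(h)\,\cdot\big),\ t\ge0\Big)\xrightarrow[h\to0]{\rm law}U\qquad\text{in }C([0,\infty),C_0(\mathbb R)).$$

*Moreover, $U_0=0$, and for $t>0$ the function $U_t$ is nonzero and compactly supported. For every $r>0$, the field $(r^{-a}U_{r^2t}(rx))$ has the same law as $U$.*

As $B$ is arbitrary, the convergence holds jointly with $(\zeta,X)$, and $U$ is independent of this pair. The theorem does not assume uniqueness for (1.1), and the solution need not be Markov. It cannot extend to $\gamma\ge1$, since solutions of (1.2) then remain strictly positive [14].

For (1.2) we can say more. This equation is well posed in law, and we write $\mathbb P_f$ for the law of the solution started from $f$.

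**Theorem 1.2.** *For equation* (1.2), *$\zeta$ is almost surely finite and $(\zeta,X)$ has a density. There are $C,\rho>0$, depending only on $\gamma$, such that for all nonzero $f\in\mathcal E$ and all $T>0$,*

$$d_{\rm TV}\Big(\operatorname{Law}_{\mathbb P_f}\big(u_{\zeta-t}(X+\cdot),\,t\le T\big),\ \operatorname{Law}(U_t,\,t\le T)\Big)\le C\Big(\frac{T^\nu}{\|f\|_1}\Big)^\rho.$$

The bound depends on $f$ only through its mass, however that mass is spread out.

Our starting point is the work of Goldschmidt and Haas [6, 7] on self-similar fragmentations $F$ of index $\alpha<0$. They proved that $\varepsilon^{1/\alpha}F(\zeta-\varepsilon\,\cdot)$ has a self-similar limit for the stable fragmentations, and for nongeometric finite dislocation measures under a moment condition. They conjectured the same for other fragmentations. We ask instead whether the phenomenon needs the pieces of the system to evolve independently. It does not. Indeed, let $F(t)$ be the ranked sequence of masses of the connected components of $\{u_t>0\}$ in (1.2). These blocks split, merge and interact, and Theorem 1.2 gives a scaling limit of the same form, with $\alpha=-1/\nu$.

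For spatial models, the closest result is Tribe's theorem [20] that a normalized superprocess converges to a point mass at its extinction time. Finer information is contained in the Williams decompositions along the last surviving line of descent [1, 4, 18]. All these arguments use the branching property, which (1.2) has only when $\gamma=1/2$. For general $\gamma$, much is known about compactness of the support [8, 9, 10, 12, 15, 19]. When $\gamma\ne1/2$, we know of no earlier proof of single-point extinction or of the existence of an extinction profile.

Our proof does not use a genealogy or a spine, and it gives no explicit formula for $U$. It has three steps. In Section 2 we bound the probability of local survival linearly in the local mass. In Section 3 we deduce that unwanted mass, wherever it lies, can be erased by a change of measure of bounded cost.

The second step, in Section 4, is a substitute for the branching property. The numbers $y^\gamma$, $w^\gamma$ and $(y+w)^\gamma$ are the sides of a triangle. This allows us to correlate the noises of two solutions $y,w$ of (1.2) so that $y+w$ is again a solution. The correlation stays away from $\pm1$, so $w$ can be erased without altering the law of $y$. It follows that the solution forgets its past with a fixed probability at each scale, which gives Theorem 1.2.

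The third step, in Section 5, passes to general coefficients by a compactness argument, applied at times when the population forms a single cluster.

Goldschmidt and Haas observed that their limit provides an invariant measure [7, Theorem 1.2]. This is also true here, and the uniformity in Theorem 1.2 yields uniqueness as well. Let $\mathcal I$ be the $\sigma$-field of translation-invariant Borel subsets of $\mathcal E\setminus\{0\}$. A measure $\pi$ on $\mathcal I$ is *invariant* if $\int\mathbb P_f(u_s\in A)\pi(df)=\pi(A)$ for all $s\ge0$ and $A\in\mathcal I$. It is *locally finite* if $\pi\{\|f\|_1\le m\}<\infty$ for all $m$.

**Theorem 1.3.** *The measure $\pi(A)=\int_0^\infty\mathbb P(U_t\in A)\,dt$ is locally finite and invariant for* (1.2). *Every locally finite invariant measure is a constant multiple of $\pi$.*

This is proved in Section 6. The Appendix proves uniqueness in law for (1.2), which we need on the line for all $\gamma\in(0,1)$. Uniqueness is classical for $\gamma=1/2$ and due to Mytnik [17] for $\gamma>1/2$. For $\gamma\le1/2$ on the circle, see [21].

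## 2. A priori estimates

The estimates of this section use neither the Markov property nor the exact form of the noise. Fix $\theta\in(0,\gamma)$ and $\beta\in(\gamma,1)$ such that

$$\theta\le\tfrac12\le\beta,\qquad \kappa:=\max\Big\{\frac12,\frac{1-2\theta}{4-4\beta}\Big\}<1.$$

One may take $\theta=1/2$ if $\gamma>1/2$, and $\beta=5/8$ otherwise. Put $a'=1/(2-2\beta)$.

A continuous adapted $\mathcal E$-valued process $u$ is *admissible* if

$$\partial_tu=\tfrac12\partial_x^2u-k+g\dot W,$$

where $g$ and $k$ are predictable fields such that, for some constants $\Lambda$ and $\lambda$,

$$\Lambda^{-1}(u\wedge1)^\beta\le g\le\Lambda(u^\theta+u),\qquad 0\le k\le\lambda g.\tag{2.1}$$

The constants in this section may depend on $\Lambda,\theta,\beta$, but **not on $\lambda$**. We write $M_t=\|u_t\|_1$, and $p_t,P_t$ for the heat kernel and semigroup.

We recall some standard facts (see [19]). If $u_0$ is bounded by a deterministic element of $\mathcal E$, linear growth of $g$ and Gronwall's lemma bound all moments of $u_t(x)$, uniformly in $x$ and locally uniformly in $t$. Also $\mathbb Eu_t\le\mathbb EP_tu_0$. By Hölder's inequality, all moments of positive order then decay faster than exponentially in $x$. This justifies the mild formulation and the Itô isometries below. It also shows that $M$ is a supermartingale, that $\mathbb E\iint k\le\mathbb EM_0$, and that $M$ is a martingale if $k=0$. In particular, the state $0$ is absorbing. General initial values are handled by conditioning on events in $\mathcal F_0$.

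### 2.1. Local extinction

For $s\ge0$, $x\in\mathbb R$ and $0<r\le1$, define a *box* and its *core* by

$$Q=[s,s+2r^2]\times[x-2r,x+2r],\qquad Q'=[s+r^2,s+2r^2]\times[x-r,x+r].$$

The next lemma uses Krylov's idea [12] of bounding the quadratic variation by the incoming mass, within an iteration of De Giorgi type. The point is that the bound is linear, so it can be summed over boxes.

**Lemma 2.1.** *Let $u$ be admissible and $Z=r^{-3-a'}\iint_Qu$. For every $\eta\in(0,\infty]$,*

$$\mathbb P(u\not\equiv0\text{ on }Q',\ Z<\eta)\le C\,\mathbb E[Z\wedge\eta].$$

*Proof.* Only $k\ge0$ and the lower bound on $g$ will enter the estimates. For $r\le1$, these properties pass to $r^{-a'}u_{s+r^2t}(x+r\,\cdot)$, whose noise coefficient is $r^{-a'\beta}g$. We may therefore take $s=x=0$ and $r=1$. For real $n\ge0$, let

$$Q_n=[1-2^{-n},2]\times[-1-2^{-n},1+2^{-n}],$$

and let $Z_n(t)$ be the integral of $u$ over the part of $Q_n$ before time $t$.

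*Step 1.* We claim that there is $D>1$ with the following property. If $n\ge0$ is an integer and $T\le2$ is a stopping time with $Z_n(T)\le D^{-n-1}$, then

$$\mathbb P(Z_{n+1}(T)\ge y)\le D^{n+1}y^{-\beta}\,\mathbb EZ_n(T),\qquad 0<y\le1.\tag{2.2}$$

Take a smooth $\chi:[0,2]\times\mathbb R\to[0,1]$ which equals $1$ on $Q_{n+1/2}$, vanishes outside $Q_n$ and at time $0$, and satisfies $|\partial_t\chi|+|\partial_x\chi|+|\partial_x^2\chi|\le C4^n$. Then

$$\big(\partial_t-\tfrac12\partial_x^2\big)(\chi u)=\big(\partial_t\chi+\tfrac12\partial_x^2\chi\big)u-\partial_x(u\,\partial_x\chi)-\chi k+\chi g\dot W.\tag{2.3}$$

Integrating in space and time and using $u\ge0$, we see that $N_t=\int_0^t\!\int\chi g\,dW$ satisfies $N_t\ge-C4^nZ_n(t)$.

For $z\in(0,1]$, let $S=T\wedge\inf\{t:|N_t|\ge z\}$. Since $\mathbb EN_S=0$,

$$\mathbb E|N_S|=2\mathbb EN_S^-\le A:=C4^n\,\mathbb EZ_n(T).$$

Hence $\mathbb P(S<T)\le A/z$ and $\mathbb E\langle N\rangle_S=\mathbb EN_S^2\le zA$. Set

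$$I_t(x)=\int_0^{t\wedge S}\!\!\int p_{t-s}(x-x')\,(\chi g)(s,x')\,W(ds,dx').$$

The Itô isometry gives $\mathbb E\int_0^2\|I_t\|_2^2dt\le C\,\mathbb E\langle N\rangle_S\le CzA$. Thus, outside an event of probability at most $CA/z$,

$$S=T\qquad\text{and}\qquad\langle N\rangle_T+\int_0^2\|I_t\|_2^2\,dt\le z^2.\tag{2.4}$$

The derivatives of $\chi$ are supported at parabolic distance at least $c2^{-n}$ from $Q_{n+1}$. At such distances $p+|\partial_xp|\le C4^n$. Duhamel's formula for (2.3) therefore gives, almost everywhere on $Q_{n+1}$ before time $S$,

$$u\le C16^nZ_n(T)+|I|\le\tfrac12+|I|,$$

provided $D$ is large. It follows that $u\le(u\wedge1)+I^2$ there. Moreover, $(u\wedge1)^{2\beta}\le\Lambda^2g^2$ and $2\beta\ge1$. By Jensen's inequality, on the event (2.4),

$$Z_{n+1}(T)\le C\langle N\rangle_T^{1/(2\beta)}+z^2<C_1z^{1/\beta}$$

for some constant $C_1\ge1$. Taking $z=(y/C_1)^\beta$ and enlarging $D$ proves (2.2).

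*Step 2.* Choose $\delta\le1/D$ with $D\delta^{1-\beta}\le(1-\beta)/2$. Put $\delta_0=\delta\wedge\eta$ and $\delta_n=\delta^{n+1}$ for $n\ge1$, and define

$$T_n=2\wedge\inf\{t:Z_j(t)\ge\delta_j\text{ for some integer }j\le n\},\qquad m_n=\mathbb EZ_n(T_n).$$

Then $m_0\le\mathbb E[Z\wedge\eta]$. By (2.2),

$$m_{n+1}=\mathbb E[Z_{n+1}(T_n)\wedge\delta_{n+1}]\le\frac{D^{n+1}\delta_{n+1}^{1-\beta}}{1-\beta}\,m_n\le2^{-n-1}m_n.$$

If $u\not\equiv0$ on $Q'$, then $\inf_nZ_n(2)>0$, so there is a least integer $n$ with $Z_n(2)\ge\delta_n$. If also $Z<\eta$, this integer satisfies $Z_n(T_n)=\delta^{n+1}$. The probability in the statement is thus at most

$$\sum_{n\ge0}\delta^{-n-1}m_n\le m_0\sum_{n\ge0}\delta^{-n-1}2^{-n(n+1)/2}\le Cm_0.\qquad\square$$

We record two consequences. First, fix $t>0$ and take $r=\sqrt t\wedge1$, $s=t-r^2$ and $\eta=\infty$. Summing over $x\in r\mathbb Z$ gives

$$\mathbb E\,\#\{x\in r\mathbb Z:u_t\not\equiv0\text{ on }[x-r,x+r]\}\le Cr^{-1-a'}\mathbb EM_0.\tag{2.5}$$

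In particular,

$$\mathbb P(u_1\ne0)\le C\,\mathbb EM_0,\qquad \mathbb E\operatorname{Leb}\{u_t>0\}\le C(t\wedge1)^{-a'/2}\,\mathbb EM_0.\tag{2.6}$$

Second, for $0<t_0<T$, a covering by cores with $r=\sqrt{t_0}\wedge1$ gives

$$\mathbb P\big(u\not\equiv0\text{ on }[t_0,T]\times\{|x|>R\}\big)\le C(t_0)\,\mathbb E\int_0^{T+2}\!\!\int_{|x|>R-3}P_tu_0(x)\,dx\,dt.\tag{2.7}$$

So the restriction of $u$ to $[t_0,T]\times\mathbb R$ almost surely has compact support.

### 2.2. Second moments

**Lemma 2.2.** *If $u$ is admissible and $M_0\le K$, then for $0<t\le3$,*

$$\mathbb E\|u_t\|_2^2\le C_Kt^{-1/2},\qquad \mathbb E\int_0^t\|g_s\|_2^2\,ds\le C_Kt^{1-\kappa}.$$

*In particular, if $k=0$, then $\mathbb E(M_t-M_0)^2\le C_Kt^{1-\kappa}$.*

*Proof.* By Hölder's inequality and (2.6),

$$\mathbb E\int u_t^{2\theta}\le(\mathbb EM_t)^{2\theta}\big(\mathbb E\operatorname{Leb}\{u_t>0\}\big)^{1-2\theta}\le C_Kt^{-\kappa}.$$

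Writing $e(t)=\mathbb E\|u_t\|_2^2$, we obtain $\mathbb E\|g_t\|_2^2\le C_K(t^{-\kappa}+e(t))$. The mild form and $k\ge0$ now give

$$e(t)\le C_Kt^{-1/2}+C_K\int_0^t(t-s)^{-1/2}\big(s^{-\kappa}+e(s)\big)\,ds.$$

Since $\kappa<1$, the term $s^{-\kappa}$ contributes at most $C_Kt^{-1/2}$. The singular form of Gronwall's lemma proves the first bound, and the second follows. $\square$

We will twice use the elementary inequality

$$v\le L(v\wedge1)+v^2/L,\qquad v\ge0,\ L\ge1.\tag{2.8}$$

**Lemma 2.3.** *There are $K_0,\delta,c>0$ such that, if $u$ is admissible with $k=0$ and $M_0=1$, then $\mathbb P(u_1\in\mathcal G)\ge c$, where*

$$\mathcal G=\Big\{f\in\mathcal E:\ \|f\|_1\le K_0,\ \int_j^{j+1}(f\wedge1)\ge\delta\text{ for some }j\in\mathbb Z\Big\}.$$

*Proof.* Lemma 2.2 and the Paley–Zygmund inequality give $\mathbb P(M_1\ge1/2)\ge2c$ for some $c>0$. Take $K_0$ large. By (2.5) and Lemma 2.2, outside an event of probability $c$ we have $M_1\le K_0$ and $\|u_1\|_2^2\le K_0$, and at most $K_0$ intervals $[j,j+1]$ meet $\{u_1>0\}$. If also $M_1\ge1/2$, one of these intervals carries mass at least $1/(2K_0)$. Integrating (2.8) over it with $L=4K_0^2$ gives the result, with $\delta=1/(16K_0^3)$. $\square$

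## 3. Erasing mass

A shift of the white noise only needs to act on the support of the solution. By (2.6), this set has bounded expected area, even if its diameter is very large. This leads to the following lemma.

**Lemma 3.1.** *Let $w$ be admissible with $k=0$ and $\|w_0\|_1\le K$. Suppose that its noise has the form*

$$\dot W=\xi\,\dot W_1+\sqrt{1-\xi^2}\,\dot W_2,$$

*where $W_1,W_2$ are independent white noises and $\xi$ is predictable with $|\xi|\le\xi_0<1$. Let $A\subset\mathbb R$ be closed, possibly empty, and let $\eta>0$. Then there are a probability measure $\mathbb Q\ll\mathbb P$ and a constant $c=c(\eta,K,\xi_0,\Lambda)>0$ such that:*

(a) *under $\mathbb Q$, $W_1$ is a white noise, and $w$ is admissible with the same $\Lambda$ and with $k=0$ on $[0,\infty)\times A$;*

(b) *with $\mathbb Q$-probability at least $1-\eta$, $w_3$ vanishes at all points at distance at least $3$ from $A$;*

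(c) *$\mathbb E_{\mathbb P}Y\ge c\,(\mathbb E_{\mathbb Q}Y-\eta)$ for every random variable $Y$ with values in $[0,1]$.*

*Proof.* Let $O=\{(t,x):1\le t\le3,\ x\notin A,\ w_t(x)>0\}$, and let $V_t$ be the area of the part of $O$ before time $t$. This is finite by (2.6). For $\lambda\ge1$, set

$$D_t=\exp\Big(-\lambda\int_0^t\!\!\int\mathbf 1_O\,dW_2-\tfrac12\lambda^2V_t\Big).$$

Stopped when $V$ reaches $L$, this is a martingale, which defines a measure $\mathbb Q_L$. By Girsanov's theorem, $w$ is admissible under $\mathbb Q_L$. Hence (2.6) gives

$$\mathbb E[D_3;V_3<L]=\mathbb Q_L(V_3<L)\ge1-C/L.$$

Thus $\mathbb ED_3=1$. Put $\mathbb Q=D_3\cdot\mathbb P$. Then (a) holds, with $k=\lambda g\sqrt{1-\xi^2}\,\mathbf 1_O$.

Since $\mathbb E_{\mathbb Q}\iint k\le K$ and $g\ge\Lambda^{-1}(w\wedge1)$, we have $\mathbb E_{\mathbb Q}\iint_O(w\wedge1)\le C/\lambda$. Lemma 2.2 and (2.8), with $L=\sqrt\lambda$, give

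$$\mathbb E_{\mathbb Q}\int_1^3\!\!\int_{A^c}w\le C\lambda^{-1/2}.$$

Apply Lemma 2.1 to each box $[1,3]\times[j-2,j+2]$, $j\in\mathbb Z$, which avoids $[1,3]\times A$, and sum over $j$. The event in (b) fails with $\mathbb Q$-probability at most $C\lambda^{-1/2}$. Fix $\lambda$ so that this is at most $\eta$.

Finally, with $\widetilde W_2$ the white noise under $\mathbb Q$,

$$\log D_3=-\lambda\iint\mathbf 1_O\,d\widetilde W_2+\tfrac12\lambda^2V_3.$$

By (2.6), $\mathbb E_{\mathbb Q}|\log D_3|\le C\lambda^2$. Hence $\mathbb Q(D_3>1/c)\le\eta$ for $c=\exp(-C\lambda^2/\eta)$, and (c) follows. $\square$

The first application is a separation estimate, in the spirit of those for nonintersecting Brownian paths [13]. It is needed only in Section 5. Let

$$\mathcal N_K=\{f\in\mathcal E:\ \operatorname{supp}f\subset[-K,K],\ \|f\|_2\le K,\ \|f\|_1\ge1/K\}.$$

**Proposition 3.2.** *There are $K,c>0$ such that, if $u$ is admissible with $k=0$ and $M_0=1$, then $u_4$ has a translate in $\mathcal N_K$ with probability at least $c$.*

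*Proof.* By Lemma 2.3, we may condition on $u_1\in\mathcal G$. Let $w_t=u_{1+t}(j+\cdot)$, where $j$ is the least integer as in the definition of $\mathcal G$. Apply Lemma 3.1 with $\xi=0$ and $A=[-2,2]$.

The function $\psi(x)=(4-x^2)_+^3$ is supported in $A$, is at least $1$ on $[0,1]$, and satisfies $\psi''\ge-C\psi$. By (a), $\mathbb E_{\mathbb Q}\langle w_3,\psi\rangle\ge e^{-3C/2}\delta$. By Lemma 2.2, $\mathbb E_{\mathbb Q}\|w_3\|_2^2\le C$. The Paley–Zygmund and Markov inequalities give $K\ge5$ and $c_1>0$, independent of $\eta$, such that

$$\mathbb Q\big(\|w_3\|_1\ge1/K,\ \|w_3\|_2\le K\big)\ge3c_1.$$

Take $\eta=c_1$. Then (b) gives $\mathbb Q(w_3\in\mathcal N_K)\ge2c_1$, and (c) completes the proof. $\square$

## 4. The self-similar equation

This section concerns (1.2) and proves Theorem 1.2. Solutions exist from every $f\in\mathcal E$ [19], and they are unique in law by Proposition A.1. Consequently, $(\mathbb P_f)$ is a strong Markov family, and it is covariant under translations and under the scalings

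$$u^{(r)}_t(x)=r^{-a}u_{r^2t}(rx).$$

Such a scaling multiplies masses by $r^{-2\nu}$. Solutions are admissible, so (2.6), Lemma 2.2 and scaling give

$$\mathbb P_f(\zeta>t)\le C\,\frac{\|f\|_1}{t^\nu},\qquad \mathbb P_f(\zeta\le t)\le C\Big(\frac{t^\nu}{\|f\|_1}\Big)^{\rho_0},\tag{4.1}$$

where $\rho_0=(1-\kappa)/\nu$. In particular, $\zeta<\infty$ almost surely.

### 4.1. A substitute for the branching property

For $y,w>0$, define

$$\xi(y,w)=\frac{(y+w)^{2\gamma}-y^{2\gamma}-w^{2\gamma}}{2y^\gamma w^\gamma},$$

and let $\xi=0$ if $yw=0$. This is the correlation between adjacent increments, of lengths $y$ and $w$, of fractional Brownian motion with Hurst index $\gamma$.

We have $|\xi|<1$, since $|y^\gamma-w^\gamma|<(y+w)^\gamma<y^\gamma+w^\gamma$. Moreover, $\xi$ is a continuous function of $w/y$ which tends to $0$ at $0$ and at $\infty$. Therefore

$$\xi_0:=\sup|\xi|<1.\tag{4.2}$$

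**Proposition 4.1.** *For all $f,f'\in\mathcal E$, the system*

$$\begin{aligned}\partial_ty&=\tfrac12\partial_x^2y+y^\gamma\dot W_1,\\ \partial_tw&=\tfrac12\partial_x^2w+w^\gamma\Big(\xi(y,w)\dot W_1+\sqrt{1-\xi(y,w)^2}\,\dot W_2\Big),\end{aligned}$$

*with independent white noises $W_1,W_2$, has a continuous $\mathcal E^2$-valued weak solution started from $(f,f')$. The processes $y$, $w$ and $y+w$ have laws $\mathbb P_f$, $\mathbb P_{f'}$ and $\mathbb P_{f+f'}$.*

*Proof.* Existence follows from the usual scheme [19]. The noise coefficients are continuous on the quadrant, and are bounded by $y^\gamma$ in the first equation and by $w^\gamma$ in the second. Approximate them locally uniformly by Lipschitz coefficients which obey the same bounds and vanish for $y\le1/n$ and for $w\le1/n$, respectively. Each component of the approximating solution solves the deterministic heat equation where it is smaller than $1/n$, so it is nonnegative by the maximum principle. The moment bounds recalled in Section 2 are uniform in $n$. Kolmogorov's criterion gives tightness in $C([0,\infty),\mathcal E^2)$, and every limit point solves the martingale problem of the system.

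The noises of $y$ and $w$ have quadratic variation densities $y^{2\gamma}$ and $w^{2\gamma}$. For $y+w$ the density is

$$(y^\gamma+\xi w^\gamma)^2+(1-\xi^2)w^{2\gamma}=(y+w)^{2\gamma}.$$

So all three processes solve (1.2). $\square$

For $\gamma=1/2$ we have $\xi=0$, and this is the branching property.

**Corollary 4.2.** *For all $K,\eta>0$ there is $c>0$ with the following property. If $f\le F$ are in $\mathcal E$ with $\|F\|_1\le K$, and $\varphi:\mathcal E\to[0,1]$ is measurable, then*

$$\mathbb E_F\varphi(u_3)\ge c\big(\mathbb E_f\varphi(u_3)-\eta\big).$$

*Proof.* Start $(y,w)$ from $(f,F-f)$. By (4.2), Lemma 3.1 applies to $w$, with $A=\varnothing$ and $\eta/2$ in place of $\eta$. Under $\mathbb Q$, the process $y$ still has law $\mathbb P_f$, because $W_1$ is still a white noise. Also $\mathbb Q(w_3=0)\ge1-\eta/2$. Now use (c) with $Y=\varphi(y_3+w_3)$. $\square$

### 4.2. Loss of memory

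Write $S(m)=\inf\{t:M_t\le m\}$.

**Lemma 4.3.** *There are $L>1$ and $c>0$ such that $S=4\wedge S(1/L)$ satisfies*

$$\mathbb E_{f'}\varphi(u_S)-\mathbb E_f\varphi(u_S)\le1-c$$

*for all $f,f'$ of mass $1$ and all translation-invariant measurable $\varphi:\mathcal E\to[0,1]$.*

*Proof.* Let $\mathcal G$ and $\delta$ be as in Lemma 2.3, and let $\varepsilon=\delta^2/4$. Put

$$\varphi_1=\varphi\,\mathbf 1_{\{\|\cdot\|_1\ge\varepsilon\}},\qquad\varphi_2=(1-\varphi)\,\mathbf 1_{\{\|\cdot\|_1\ge\varepsilon\}}.$$

We first show that, for some constant $c_2>0$,

$$\mathbb E_F\varphi_1(u_3)+\mathbb E_{F'}\varphi_2(u_3)\ge c_2\qquad\text{for all }F,F'\in\mathcal G.\tag{4.3}$$

We are free to translate $F$ and $F'$ separately, so assume that $j=0$ for both. Since $v\wedge v'\ge(v\wedge1)(v'\wedge1)$,

$$\int_{-1}^1\|F\wedge F'(\cdot+z)\|_1\,dz\ge\delta^2.$$

After a further translation of $F'$, the function $F_0=F\wedge F'$ therefore has mass in $[2\varepsilon,K_0]$. By Lemma 2.2 and the Paley–Zygmund inequality,

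$$\mathbb E_{F_0}\varphi_1(u_3)+\mathbb E_{F_0}\varphi_2(u_3)=\mathbb P_{F_0}(M_3\ge\varepsilon)\ge c_1>0.$$

Corollary 4.2, applied to $F_0\le F$ and to $F_0\le F'$ with $\eta=c_1/4$, gives (4.3).

By Lemma 2.3 and the Markov property at time $1$,

$$\mathbb E_f\varphi_1(u_4)+\mathbb E_{f'}\varphi_2(u_4)\ge c_3>0.$$

As $M$ is a nonnegative martingale, the event $\{S<4,M_4\ge\varepsilon\}$ has probability at most $1/(L\varepsilon)$. Choose $L$ so that this is at most $c_3/4$. Then $\mathbb E_f\varphi(u_S)+\mathbb E_{f'}(1-\varphi)(u_S)\ge c_3/2$, as required. $\square$

Let $\mathcal C=C([0,1],C_0(\mathbb R))$, and let $R=(u_{\zeta-t},0\le t\le1)\in\mathcal C$ be the final segment of the path.

**Proposition 4.4.** *There are $C>0$ and $\rho\in(0,\rho_0)$ such that*

$$|\mathbb E_f\Phi(R)-\mathbb E_{f'}\Phi(R)|\le Cm^{-\rho}$$

*whenever $\|f\|_1,\|f'\|_1\ge m$ and $\Phi:\mathcal C\to[0,1]$ is measurable and invariant under spatial translations.*

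*Proof.* The function $H(f)=\mathbb E_f\Phi(R)$ is translation invariant. Let $\tau$ be a stopping time with $M_\tau\ge m$. The path after $\tau$ has the same final segment as the whole path, unless $\zeta<\tau+1$. By the strong Markov property and (4.1),

$$|H(f)-\mathbb E_fH(u_\tau)|\le Cm^{-\rho_0}.\tag{4.4}$$

Let $\omega(m)$ be the oscillation of $H$ on $\{\|f\|_1\ge m\}$. By (4.4) with $\tau=S(m)$, it exceeds the oscillation on $\{\|f\|_1=m\}$ by at most $Cm^{-\rho_0}$.

For two states of mass exactly $m$, use the rescaled form of Lemma 4.3. Its stopping time $S$ satisfies $M_S\ge m/L$. Take for $\varphi$ the function $H$, normalized affinely to have infimum $0$ and supremum $1$ on $\{\|f\|_1\ge m/L\}$, and set to zero elsewhere. (If $H$ is constant on this set, the lemma is not needed.) Together with (4.4) for $\tau=S$, this gives

$$\omega(m)\le(1-c)\,\omega(m/L)+Cm^{-\rho_0}.$$

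Since $\omega\le1$, iteration proves the claim. $\square$

### 4.3. Proof of Theorem 1.2

Define the *extinction set*

$$\mathcal X=\big\{x:(\zeta,x)\text{ lies in the closure of }\{u>0\}\big\}.$$

By (2.7), it is compact and nonempty. If it consists of one point $X$, then $\operatorname{supp}u_t\to\{X\}$ as $t\uparrow\zeta$, again by (2.7).

*Step 1: a single point.* The diameter $\Delta$ of $\mathcal X$ is a translation-invariant function of $R$. Fix nonzero $f,f'$ and $d>0$. For small $r$, the rescaled state $f^{(r)}$ has larger mass than $f'$. By Proposition 4.4,

$$\mathbb P_f(\Delta>rd)=\mathbb P_{f^{(r)}}(\Delta>d)\le\mathbb P_{f'}(\Delta>d)+C\|f'\|_1^{-\rho}.$$

Let $r\to0$, then $d\to\infty$, and finally $\|f'\|_1\to\infty$. We obtain $\mathbb P_f(\Delta>0)=0$.

*Step 2: the limit.* The centered segment $(u_{\zeta-t}(X+\cdot),t\le1)$ is also a translation-invariant function of $R$. By Proposition 4.4, its laws form a Cauchy family in total variation as $\|f\|_1\to\infty$. They therefore converge, with error at most $C\|f\|_1^{-\rho}$.

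By scaling, the segments of length $T$ converge to the rescaled limit, with error at most $C(T^\nu/\|f\|_1)^\rho$. These limits are consistent as $T$ varies. They define a process $U$ with the self-similarity stated in Theorem 1.1. On $\{\zeta>T\}$, the segment vanishes at $t=0$ and is nonzero and compactly supported for $0<t\le T$. By (4.1) and convergence in total variation, $U$ has these properties almost surely.

*Step 3: the density.* Let $\mathcal L_f$ be the law of $(\zeta,X)$ under $\mathbb P_f$. For $f\le F$, start the pair of Proposition 4.1 from $(f,F-f)$. On $\{w_t=0,\ y_t\ne0\}$, the processes $y$ and $y+w$ die at the same time and place. Thus, for every $t>0$,

$$d_{\rm TV}(\mathcal L_f,\mathcal L_F)\le C\|F-f\|_1t^{-\nu}+C(t^\nu/\|f\|_1)^{\rho_0}.$$

Comparing two states with their minimum, we see that $f\mapsto\mathcal L_f$ is continuous on $\mathcal E\setminus\{0\}$, from the $L^1$ norm to total variation.

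A spatial translate of $\mathcal L_f$ is of the form $\mathcal L_{f(\cdot-x)}$. The law of $(\zeta-s,X)$ differs from $\mathbb E_f[\mathcal L_{u_s};\zeta>s]$ by a measure of mass $\mathbb P_f(\zeta\le s)$, and $u_s\to f$ in $L^1$ as $s\to0$. Hence translations of the plane act continuously on $\mathcal L_f$ in total variation. So $\mathcal L_f$ is the total variation limit of its mollifications, and is absolutely continuous. $\square$

## 5. Convergence for general coefficients

We now prove Theorem 1.1. Most of the work concerns the *reduced case*, in which $b=0$ and $\sigma(v)v^{-\gamma}$ is constant on $[h_0,\infty)$. We assume this until the last step.

### 5.1. Preliminaries

Let $\sigma_h(v)=\sigma(hv)/\sigma(h)$ and $\mu(h)=h\ell(h)$. For a stopping time $\tau$ and an $\mathcal F_\tau$-measurable point $x_0$, the *process rescaled at height $h$* is

$$v_t(x)=h^{-1}u_{\tau+\ell(h)^2t}\big(x_0+\ell(h)x\big).\tag{5.1}$$

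It solves (1.1) with coefficients $(0,\sigma_h)$, and its initial mass is $M_\tau/\mu(h)$.

By the uniform convergence theorem for regularly varying functions, $\sigma_h(v)\to v^\gamma$ locally uniformly on $[0,\infty)$ as $h\to0$. Potter's bounds [2, Section 1.5] hold globally in the reduced case: for each $\epsilon>0$ there is $\Lambda\ge1$ such that

$$\Lambda^{-1}\min(v^{\gamma-\epsilon},v^{\gamma+\epsilon})\le\sigma_h(v)\le\Lambda\max(v^{\gamma-\epsilon},v^{\gamma+\epsilon}),\qquad h,v>0.$$

Fix $\epsilon$ with $\theta\le\gamma-\epsilon$ and $\gamma+\epsilon\le\beta$. Then all the processes (5.1) are admissible with the same $\Lambda$, and

$$\mu(Lh)/\mu(h)=L^3/\sigma_h(L)^2\ge L/\Lambda^2,\qquad L\ge1.\tag{5.2}$$

Letting $h\to\infty$ in (5.1) and using (2.6) shows that $\zeta<\infty$ almost surely.

We do not yet know that the extinction set is a point. For a path $v$, put $X(v)=\min\mathcal X(v)$ and

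$$\Gamma(v)=\Big(\big(v_{\zeta(v)-t}(X(v)+\cdot),\ t\le1\big),\ \operatorname{diam}\mathcal X(v)\Big)\in\mathcal C\times[0,\infty).$$

Let $\Gamma_\infty=((U_t,t\le1),0)$. We work on the time interval $[0,1]$ only to lighten the notation. The same proof applies to any $[0,T]$.

**Lemma 5.1.** *Let $h_n\to0$, and let $v^n$ solve* (1.1) *with coefficients $(0,\sigma_{h_n})$. Suppose that $v_0^n\in\mathcal N_K$ and $\|v_0^n\|_1\ge m$ almost surely. Then, for every continuous $\Phi:\mathcal C\times[0,\infty)\to[0,1]$,*

$$\limsup_n\Big(\big|\mathbb E\Phi(\Gamma(v^n))-\mathbb E\Phi(\Gamma_\infty)\big|+\mathbb P(\zeta(v^n)\le1)\Big)\le Cm^{-\rho},$$

*where $C$ does not depend on $K$.*

*Proof.* It suffices to prove that every subsequence has a further subsequence along which the bound holds.

*Step 1: a limiting solution.* We have $P_tv^n_0\le C_Kt^{-1/4}$ and $\sigma_{h_n}(z)\le C(1+z)$. By the Burkholder and Gronwall inequalities, $\sup_{n,x}\mathbb Ev_t^n(x)^q\le C_{K,q,T}\,t^{-q/4}$ for $q\ge2$ and $t\le T$. Kolmogorov's criterion gives tightness in $C((0,\infty)\times\mathbb R)$. By Skorokhod's representation, we may assume that $v^n\to v$ locally uniformly on $(0,\infty)\times\mathbb R$, almost surely.

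By (2.7), for all $0<t_0<T$,

$$\lim_{A\to\infty}\sup_n\mathbb P\big(v^n\not\equiv0\text{ on }[t_0,T]\times\{|x|>A\}\big)=0.\tag{5.3}$$

So $v$ has compact support on each strip $[t_0,T]\times\mathbb R$. In probability, the convergence is uniform on such strips and the masses converge. The moment bounds and the convergence of $\sigma_{h_n}$ show that $v$ solves the martingale problem of (1.2) on $(0,\infty)$.

By Lemma 2.2, we can fix $t_0>0$, depending on $K$ and $m$, such that $\mathbb P(\|v_{t_0}\|_1<m/2)\le m^{-\rho}$. Let $G=\{v_{t_0+1}\ne0\}$. Applying (4.1) and Theorem 1.2 from time $t_0$, we obtain

$$\mathbb P(G^c)+\big|\mathbb E[\Phi(\Gamma(v));G]-\mathbb E\Phi(\Gamma_\infty)\big|\le Cm^{-\rho}.$$

It remains to show that $\zeta(v^n)\to\zeta(v)$ and $\Gamma(v^n)\to\Gamma(v)$ in probability on $G$.

*Step 2: convergence of the supports.* Let $Q\subset(0,\infty)\times\mathbb R$ be a box. On $\{v\equiv0\text{ on }Q\}$ we have $\iint_Qv^n\to0$. Lemma 2.1, with $\eta$ arbitrarily small, therefore gives

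$$\mathbb P\big(v\equiv0\text{ on }Q,\ v^n\not\equiv0\text{ on }Q'\big)\to0.$$

Pass to a subsequence along which these probabilities are summable for every box with rational parameters. Let $\Sigma$ and $\Sigma_n$ be the closures of $\{v>0\}$ and $\{v^n>0\}$. By the Borel–Cantelli lemma and a finite covering by interiors of cores, almost surely every compact subset of $(0,\infty)\times\mathbb R$ which avoids $\Sigma$ also avoids $\Sigma_n$ for all large $n$.

Work on $G$, and write $\zeta,X$ for the extinction time and the unique extinction point of $v$. Given $\varepsilon,A>0$, for all small $\varepsilon'>0$ the compact set

$$\big\{(t,x):|t-\zeta|\le\varepsilon',\ |x|\le A,\ |x-X|\ge\varepsilon\big\}\ \cup\ \big(\{\zeta+\varepsilon'\}\times[-A,A]\big)$$

avoids $\Sigma$, and hence eventually avoids $\Sigma_n$. Also $v^n_{\zeta-\varepsilon'}\ne0$ eventually. In view of (5.3), it follows that $\zeta(v^n)\to\zeta$ and $\mathcal X(v^n)\to\{X\}$ in probability on $G$. Uniform convergence on strips now gives $\Gamma(v^n)\to\Gamma(v)$ in probability on $G$. $\square$

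### 5.2. Proof of Theorem 1.1

Let $u^h$ be the process (5.1) with $\tau=0$ and $x_0=0$.

*Step 1: convergence in the reduced case.* Take $K,c$ from Proposition 3.2, and fix $L>\Lambda^2$ with $K\Lambda^2/L\le c/2$. Put

$$S_i=S\big(\mu(L^ih)\big),\qquad\tau_i=S_i+4\ell(L^ih)^2.$$

By (5.2), $S_i\le S_{i-1}$. Let $A_i$ be the event that $\tau_i<S_{i-1}$ and that $u_{\tau_i}$, rescaled at height $L^ih$, has a translate in $\mathcal N_K$. It belongs to both $\mathcal F_{\tau_i}$ and $\mathcal F_{S_{i-1}}$.

Suppose that $M_0\ge\mu(L^ih)$. By Proposition 3.2, the second requirement in $A_i$ holds with probability at least $c$, given $\mathcal F_{S_i}$. If it holds and the first requirement fails, then $M$ climbs from $\mu(L^{i-1}h)$ to at least $\mu(L^ih)/K$. By the maximal inequality and (5.2),

$$\mathbb P(A_i\mid\mathcal F_{S_i})\ge c-K\,\frac{\mu(L^{i-1}h)}{\mu(L^ih)}\ge\frac c2.$$

Fix $n$. As $h\to0$, the probability that none of $A_{2n},\dots,A_{n+1}$ occurs is therefore at most $(1-c/2)^n+o(1)$.

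For $n<i\le2n$, let $B_i=A_i\setminus\bigcup_{i<j\le2n}A_j$, which belongs to $\mathcal F_{\tau_i}$. Condition on $B_i$. Let $v$ be the process (5.1) at height $h$, with $\tau=\tau_i$ and with $x_0$ the midpoint of the convex hull of $\operatorname{supp}u_{\tau_i}$. By Potter's bounds, $v_0\in\mathcal N_{K'}$ for some $K'$ which depends on $n$ but not on $h$. By (5.2), $\|v_0\|_1\ge L^n/(K\Lambda^2)$. Moreover, $\Gamma(u^h)=\Gamma(v)$ when $\zeta(v)>1$. Applying Lemma 5.1 for each $i$, we obtain

$$\limsup_{h\to0}\big|\mathbb E\Phi(\Gamma(u^h))-\mathbb E\Phi(\Gamma_\infty)\big|\le(1-c/2)^n+CL^{-n\rho}.$$

Letting $n\to\infty$ shows that $\Gamma(u^h)\to\Gamma_\infty$ in law. The second coordinate of $\Gamma(u^h)$ is $\operatorname{diam}\mathcal X(u)/\ell(h)$, and $\ell(h)\to0$. Hence $\mathcal X(u)$ is almost surely a point, which proves (i). The first coordinate gives (ii) without conditioning.

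*Step 2: conditioning.* Let $B\in\mathcal F_{S(\varepsilon)}$ have positive probability. Step 1 applies to $(u_{S(\varepsilon)+t})_{t\ge0}$ under $\mathbb P(\cdot\mid B)$. Since $S(\varepsilon)<\zeta$, this shift does not change $\Gamma(u^h)$ for small $h$. Therefore

$$\mathbb E[Y\,\Phi(\Gamma(u^h))]\to\mathbb E[Y]\,\mathbb E\Phi(\Gamma_\infty)\tag{5.4}$$

for $Y=\mathbf 1_B$. As $\varepsilon\downarrow0$ we have $S(\varepsilon)\uparrow\zeta$, so $u$ is measurable with respect to $\bigvee_\varepsilon\mathcal F_{S(\varepsilon)}$. By conditioning on this $\sigma$-field and approximating in $L^1$, (5.4) extends to every integrable $Y$. This proves (ii) in the reduced case.

*Step 3: the general case.* Assume only (H). Let $\tilde\sigma$ equal $\sigma$ on $[0,h_0]$ and $\sigma(h_0)(v/h_0)^\gamma$ beyond. Put $q=b/\sigma$ on $(0,h_0]$ and $q(0)=0$. Then $|q(v)|\le Cv^\epsilon$ for some $\epsilon>0$. For rational $s\ge0$, let

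$$T_s=\inf\Big\{t\ge s:\ \|u_t\|_\infty\ge h_0\ \text{ or }\ \int_s^t\|q(u_r)\|_2^2\,dr\ge1\Big\}.$$

Since $u$ is continuous in $\mathcal E$ and $u_\zeta=0$, the events $G_s=\{s<\zeta<T_s\}$ cover $\{\zeta<\infty\}$.

Fix $s$ with $\mathbb P(G_s)>0$, and condition on $\{\zeta>s\}$. On an extension of the probability space, let $\tilde u$ agree with $u$ on $[s,T_s]$ and continue afterwards as a solution with coefficients $(0,\tilde\sigma)$. Such a continuation exists because the construction in [19] allows a random initial value. From time $s$ onwards,

$$\partial_t\tilde u=\tfrac12\partial_x^2\tilde u+\tilde\sigma(\tilde u)\big(\dot W+q(u)\mathbf 1_{\{t<T_s\}}\big).$$

Novikov's condition holds by the definition of $T_s$. So $\tilde u$ is a solution in the reduced case under an equivalent measure $\mathbb Q$. On $G_s$ it agrees with $u$ on $[s,\zeta]$, which gives (i) on $G_s$. For $B\subset G_s$, assertion (ii) follows from (5.4) under $\mathbb Q$, with $Y=\mathbf 1_B\,d\mathbb P/d\mathbb Q$. A general $B\subset\{\zeta<\infty\}$ is a countable disjoint union of such events. $\square$

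## 6. The invariant measure

We return to (1.2) and prove Theorem 1.3. Throughout, $G$ is an $\mathcal I$-measurable function with values in $[0,1]$, extended by $G(0)=0$, and $\mathcal P_sG(f)=\mathbb E_fG(u_s)$. By (4.1), for each $m$ there is $t_m$ such that $\mathbb P_f(\zeta>t_m)\le1/2$ whenever $\|f\|_1\le m$.

*Existence.* As in [7, Section 7], we obtain $\pi$ as a limit of potential measures. Let $J=\mathbf 1_{\{0<\|\cdot\|_1\le m\}}$ and $\Theta=\int_0^\zeta J(u_t)\,dt$. The strong Markov property and (4.1) give, for every $f$,

$$\mathbb P_f(\Theta>nt_m)\le2^{-n},\qquad\mathbb P_f(\zeta-S(m)>T)\le CmT^{-\nu}.$$

The contribution to $\mathbb E_f\Theta$ from times before $\zeta-T$ is at most $\mathbb E_f[\Theta;\zeta-S(m)>T]$. It thus tends to $0$ as $T\to\infty$, uniformly in $f$.

By the Markov property,

$$\mathbb E_f\int_0^\zeta J(u_t)\,G(u_{t+s})\,dt=\mathbb E_f\int_0^\zeta J(u_t)\,\mathcal P_sG(u_t)\,dt.$$

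Reverse time from $\zeta$ and let $\|f\|_1\to\infty$. Theorem 1.2 and the uniform estimate above yield

$$\mathbb E\int_0^\infty J(U_{t+s})\,G(U_t)\,dt=\pi(J\,\mathcal P_sG).$$

The same passage to the limit gives $\pi(J)\le\sup_f\mathbb E_f\Theta<\infty$. Letting $m\to\infty$ in the last display gives $\pi(G)=\pi(\mathcal P_sG)$.

*Uniqueness.* Let $\pi'$ be locally finite and invariant, and define $\mathbb P'=\int\mathbb P_f\,\pi'(df)$ on translation-invariant events.

We first check that $c':=\mathbb P'(\zeta\le1)$ is finite. By Lemma 2.2 and Doob's inequality, there is $t_*\in(0,1]$ such that a solution of initial mass $1$ keeps its mass in $[1/2,2]$ up to time $t_*$, with probability at least $1/2$. Therefore

$$\tfrac12t_*\,\mathbb P'(M_0>1,\ S(1)\le1)\le\int_0^2\mathbb P'(0<M_t\le2)\,dt=2\pi'\{\|f\|_1\le2\}.$$

Since also $\mathbb P'(M_0\le1)<\infty$, we get $c'<\infty$. By invariance, $\mathbb P'(\zeta\in dt)=c'\,dt$ on $(0,\infty)$.

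Fix $s>0$ and let $\Psi=\int_0^sG(u_{\zeta-t})\,dt$. By invariance, $\mathbb E'[G(u_t);t<\zeta\le t+s]$ does not depend on $t$. Integrating over $t\in[0,N]$, we find

$$N\,\mathbb E'[G(u_0);\zeta\le s]=\mathbb E'[\Psi;\zeta\le N]+O(1),\qquad N\to\infty.\tag{6.1}$$

We now replace $\{\zeta\le N\}$ by the event $A_N=\{M_0\ge m,\ S(m)\le N\}$, which belongs to $\mathcal F_{S(m)}$. We have $\mathbb P'(A_N)\le2c'(N+t_m)$, and

$$\mathbb P'(\{\zeta\le N\}\setminus A_N)\le\pi'\{\|f\|_1\le m\}.$$

Moreover, distinguishing whether $\zeta\le N+\sqrt N$ or not,

$$\mathbb P'(A_N\setminus\{\zeta\le N\})\le c'\sqrt N+CmN^{-\nu/2}\,\mathbb P'(A_N).$$

The two events therefore differ by a set of measure $o(N)$, and $\mathbb P'(A_N)=c'N+o(N)$. The strong Markov property at $S(m)$, Theorem 1.2 and (4.1) give

$$\Big|\mathbb E'[\Psi;A_N]-\mathbb P'(A_N)\,\mathbb E\int_0^sG(U_t)\,dt\Big|\le C_s\,m^{-\rho}\,\mathbb P'(A_N).$$

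Divide (6.1) by $N$, let $N\to\infty$ and then let $m\to\infty$. This yields

$$\mathbb E'[G(u_0);\zeta\le s]=c'\,\mathbb E\int_0^sG(U_t)\,dt.$$

Letting $s\to\infty$ gives $\pi'=c'\pi$. $\square$

## Appendix: Uniqueness in law

The proof below combines the convex comparison method of Cox, Fleischmann and Greven [3] (see also [11]) with a shift of the solution by a small constant.

**Proposition A.1.** *For every $\gamma\in(0,1)$ and $f\in\mathcal E$, all solutions of* (1.2) *started from $f$ have the same law.*

*Proof.* By the theory of martingale problems [5, Theorem 4.4.2], it is enough to identify the one-dimensional distributions. So fix $t>0$ and a nonnegative $\phi\in C_c^\infty(\mathbb R)$. We show that $\mathbb Ee^{-\langle u_t,\phi\rangle}$ does not depend on the solution.

Let $F$ be smooth, convex and nonincreasing on $\mathbb R$, with bounded derivatives and with $F(z)=e^{-z}$ for $z\ge0$. Fix $\eta>0$. Choose a smooth function $\varsigma$ with $0\le\varsigma(v)\le(v_+)^\gamma$, equal to $0$ for $v\le\eta/2$ and to $v^\gamma$ for $v\ge\eta$. Then $A=\varsigma^2$ has a bounded second derivative, and

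$$A(v)\le v^{2\gamma}\le A(v+\eta),\qquad v\ge0.\tag{A.1}$$

*Step 1: a lattice system.* Let $\delta=1/N$. Arrange the cells $I_i=[i\delta,(i+1)\delta)$, $-N^2\le i<N^2$, in a cycle, and let $\Delta$ be its discrete Laplacian of mesh $\delta$. With independent Brownian motions $B_i$, consider

$$dY_i=\tfrac12(\Delta Y)_i\,dr+\delta^{-1/2}\varsigma(Y_i)\,dB_i,\qquad V(r,\mathbf x)=\mathbb E_{\mathbf x}F\Big(\delta\sum_i\phi(i\delta)Y_i(r)\Big).$$

The function $V$ is smooth, with bounded derivatives in $\mathbf x$. It solves $\partial_rV=\mathcal LV$, where $\mathcal L$ is the generator of $Y$. Its Hessian $H_{ij}=\partial_i\partial_jV$ satisfies

$$\partial_rH_{ij}=\Big(\mathcal L+\frac{A'(x_i)\partial_i+A'(x_j)\partial_j}{2\delta}\Big)H_{ij}+\tfrac12(\Delta_i+\Delta_j)H_{ij}+\mathbf 1_{\{i=j\}}\frac{A''(x_i)}{2\delta}H_{ij}.$$

In the Feynman–Kac formula for this equation, the indices move as independent random walks $S,S'$ with generator $\frac12\Delta$. Hence

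$$0\le H_{ii}(r,\mathbf x)\le C\delta^2\,\mathbb E_{i,i}\Big[\phi(S_r\delta)\exp\Big(\frac{C_\eta}\delta\int_0^r\mathbf 1_{\{S_s=S'_s\}}\,ds\Big)\Big].$$

From any starting points, $\mathbb P(S_s=S'_s)\le C\delta(1+s^{-1/2})$. By Khasminskii's lemma, the exponential has a second moment which is bounded uniformly in $N$. The Cauchy–Schwarz inequality and the exponential tails of the walk then give

$$H_{ii}\ge0,\qquad\sum_i\sup_{\mathbf x}H_{ii}(r,\mathbf x)\le C_\eta\,\delta,\qquad r\le t.\tag{A.2}$$

The analogous formula for the first derivatives shows that $\partial_iV\le0$.

*Step 2: comparison.* Given a solution $u$, define $\mathbf X=(X_i)$ by

$$dX_i=\tfrac12(\Delta\mathbf X)_i\,dr+\delta^{-1}\int_{I_i}u_r(y)^\gamma\,W(dr,dy),\qquad X_i(0)=f(i\delta).$$

As $N\to\infty$,

$$\varepsilon_N:=\sup_{r\le t}\,\sup_i\,\sup_{y\in I_i}\mathbb E|X_i(r)-u_r(y)|^2\to0.$$

To see this, compare the two mild forms by the Itô isometry. The heat kernel on $\delta\mathbb Z$ converges to $p$ in $L^2([0,t]\times\mathbb R)$, by Plancherel's theorem. Truncation and periodization are negligible, because $f$ and $\mathbb Eu_r^{2\gamma}$ are bounded and decay exponentially.

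For $c\in\{0,\eta\}$, let $\mathbf X+c$ denote the vector $(X_i+c)$. Since $\Delta$ annihilates constants, Itô's formula for $V(t-r,\mathbf X(r)+c)$ gives

$$\mathbb EV(0,\mathbf X(t)+c)-V(t,\mathbf X(0)+c)=\frac1{2\delta^2}\,\mathbb E\int_0^t\sum_iH_{ii}\int_{I_i}\big(u_r(y)^{2\gamma}-A(X_i(r)+c)\big)\,dy\,dr,$$

where $H_{ii}$ is evaluated at $(t-r,\mathbf X(r)+c)$. By (A.2) and the linear growth of $A'$, replacing $X_i(r)$ by $u_r(y)$ inside $A$ changes the right side by at most $C_\eta\sqrt{\varepsilon_N}$. After this replacement, (A.1) shows that the right side is nonnegative for $c=0$ and nonpositive for $c=\eta$.

Now $\mathbb EV(0,\mathbf X(t)+c)\to e^{-c\|\phi\|_1}\mathbb Ee^{-\langle u_t,\phi\rangle}$, and $V$ is nonincreasing in each coordinate. Hence

$$V(t,\mathbf X(0))-o(1)\le\mathbb Ee^{-\langle u_t,\phi\rangle}\le e^{\eta\|\phi\|_1}\,V(t,\mathbf X(0))+o(1).$$

The number $V(t,\mathbf X(0))$ does not depend on the solution. Any two solutions $u,u'$ therefore satisfy

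$$\mathbb Ee^{-\langle u_t,\phi\rangle}\le e^{\eta\|\phi\|_1}\,\mathbb Ee^{-\langle u'_t,\phi\rangle}.$$

Let $\eta\to0$ and exchange the roles of $u$ and $u'$. $\square$
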